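\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,typearea,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}

\title{Sparsity of large common divisors in polynomial orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ and $g$ be polynomials of the same degree $d\ge 2$. The \emph{Dynamical GCD Conjecture}, a consequence of Vojta's Conjecture, predicts that $\gcd(f^n(a)-\alpha,\,g^n(b)-\beta)\le \exp(\varepsilon d^n)$ for all large $n$, unless there is an evident obstruction.

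We prove unconditionally that this inequality fails for at most $O((\log N)^2)$ indices $n\le N$. We do not prove that these indices are finite in number. A main ingredient is that the degrees of the iterated images of a plane curve under $(f,g)$ grow exponentially away from their minimum, at a rate independent of the curve, apart from explicit exceptions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper studies how often two polynomial orbits can have a large common divisor. Bugeaud--Corvaja--Zannier \cite{BCZ} proved that $\gcd(a^n-1,b^n-1)\le \exp(\varepsilon n)$ for all large $n$, when the integers $a,b\ge 2$ are multiplicatively independent. We are concerned with the following dynamical analogue. Write $f^n$ for the $n$-th iterate of $f$, and call $\alpha$ \emph{exceptional} for $f$ if $f^{-1}(\alpha)=\{\alpha\}$.

\begin{conj}[Dynamical GCD Conjecture]\label{Conj}
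Let $f,g\in\Z[z]$ have the same degree $d\ge 2$, and let $a,b,\alpha,\beta\in\Z$. Assume that the points $(f^n(a),g^n(b))$ are Zariski dense in $\A^2$, and that $\alpha$ and $\beta$ are not exceptional for $f$ and $g$ respectively. Then for each $\varepsilon>0$, all but finitely many $n$ satisfy
\begin{equation}\label{EqConj}
\gcd\big(f^n(a)-\alpha,\ g^n(b)-\beta\big)\le \exp(\varepsilon d^n).
\end{equation}
\end{conj}

Huang \cite[Thm.~A]{Huang} deduced this statement from Vojta's Conjecture, using Silverman's interpretation \cite{Sil05} of the gcd as a height on a blow-up.\footnote{Huang assumes that the orbit meets each curve in a finite set. By Xie \cite{Xie}, this is equivalent to Zariski density.} Matsuzawa \cite{Mat20} extended the conditional result to higher dimension. Hsia--Tucker \cite{HT} treated a different analogue, where the gcd is taken in a polynomial ring.

Call a polynomial \emph{special} if it is conjugate by an affine map over $\Qb$ to $z^d$ or to $\pm T_d$, where $T_d(z+z^{-1})=z^d+z^{-d}$. When $f$ and $g$ are both special, the orbits are parametrized by $S$-units, and Conjecture~\ref{Conj} follows from the work of Corvaja--Zannier \cite{CZ}, which rests on the Subspace Theorem. For other polynomials there is no such parametrization.

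The closest unconditional result in the literature is due to Matsuzawa \cite{Mat25}. For a self-map $F$ of a surface and a generic orbit, he shows that the gcd is negligible if the arithmetic degree of the orbit exceeds the square root of the topological degree of $F$. For $F=(f,g)$ both numbers equal $d$, so Conjecture~\ref{Conj} lies exactly in the case that his theorem excludes.

\vskip 0.5em
We show that \eqref{EqConj} can fail only very rarely. Our results are as follows.
\begin{enumerate}
\item Under the hypotheses of Conjecture~\ref{Conj}, at most $O((\log N)^2)$ indices $n\le N$ violate \eqref{EqConj}; see Theorem~\ref{ThmMain}.
\item For most targets $(\alpha,\beta)$ we prove a stronger estimate in mean square; see Theorem~\ref{ThmSquare}.
\item We bound from below the degrees of the iterated images of a plane curve, uniformly in the curve; see Theorem~\ref{ThmGrowth}.
\end{enumerate}
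This falls short of Conjecture~\ref{Conj}, which asks for $O(1)$ in place of $O((\log N)^2)$ and remains open.

\subsection{The number of exceptions}
We work over $\Qb$. \emph{In the whole paper, $f,g\in\Qb[z]$ have the same degree $d\ge2$.} For $a,b\in\Qb$, set
\[
F:=(f,g)\colon\A^2\to\A^2,\qquad P_n=(x_n,y_n):=F^n(a,b).
\]
Let $G(u,w)$ be the logarithmic gcd of two algebraic numbers, defined in \eqref{EqG}. It equals $\log\gcd(u,w)$ when $u,w$ are integers, not both zero.

\begin{thm}[Main Theorem]\label{ThmMain}
Assume that $\{P_n\}_{n\ge0}$ is Zariski dense in $\A^2$, and that $\alpha,\beta\in\Qb$ are not exceptional for $f,g$ respectively. Then for each $\varepsilon>0$,
\begin{equation}\label{EqMain}
\#\{n\le N: G(x_n-\alpha,y_n-\beta)>\varepsilon d^n\}=O\big((\log N)^2\big).
\end{equation}
Moreover, if $f$ and $g$ are not both special, then there are $c_1,\kappa>0$ such that the left hand side is at most $c_1\varepsilon^{-\kappa}(\log N)^2$ for all $0<\varepsilon\le1$ and all $N\ge2$.
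\end{thm}

The uniformity in $\varepsilon$ gives a saving beyond the one in Conjecture~\ref{Conj} for most $n$. Indeed, taking $\varepsilon=N^{-1/(3\kappa)}$, we get
\[
G(x_n-\alpha,y_n-\beta)\le d^n\, n^{-1/(3\kappa)}
\]
for all but $O(\sqrt N)$ indices $n\le N$.

\subsection{Estimates in mean square}
Call $\alpha$ \emph{admissible} for $f$ if it is not periodic and is not a critical value of any iterate of $f$. Theorem~\ref{ThmMain} is deduced from the following result.

\begin{thm}[Mean square estimate]\label{ThmSquare}
Assume that $a,b$ are not preperiodic for $f,g$ respectively, and let $H_0>0$. There exist $n_0$ and $c_2$, depending only on $f,g,a,b,H_0$, with the following property. Let $\alpha,\beta\in\Qb$ be admissible for $f,g$ respectively and of height at most $H_0$. For $N\ge 2$ set
\[
\Sigma(N):=\sum_{n_0\le n\le N}\left(\frac{G(x_n-\alpha,\,y_n-\beta)}{d^n}\right)^2 .
\]
\begin{enumerate}
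\item[(i)] If $\{P_n\}_{n\ge0}$ is Zariski dense and $f,g$ are not both special, then $\Sigma(N)\le c_2(\log N)^2$.
\item[(ii)] If $f,g,a,b,\alpha,\beta$ are defined over a number field $K$ and each set $F^{-k}(\alpha,\beta)$ is a single $\Gal(\Qb/K)$-orbit, then $\Sigma(N)\le c_2\log N$.
\end{enumerate}
\end{thm}

\begin{rmk}
Part (ii) applies to $f=z^2+3z+3$, $g=z^2+2$ and $\alpha=\beta=0$, over $\Q$. Indeed $f^k$ is Eisenstein at $3$, and $(f^k)'\equiv1\pmod 2$. So a root of $f^k$ generates a field of degree $2^k$ unramified at $2$, and over this field $g^k$ is still Eisenstein at each prime above $2$. For the sequences $1,7,73,5551,\ldots$ and $1,3,11,123,\ldots$, the inequality \eqref{EqConj} thus fails for $O(\varepsilon^{-2}\log N)$ indices $n\le N$, for $0<\varepsilon\le1$.
\end{rmk}

\subsection{Degrees of curves}
By a \emph{curve} we mean an irreducible reduced curve in $\A^2_{\Qb}$. It is \emph{fibral} if it is a horizontal or a vertical line. The periodic curves of $F$ were classified by Medvedev--Scanlon \cite{MS}. We need a quantitative statement about the curves which are not preperiodic.

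\begin{thm}[Uniform degree growth]\label{ThmGrowth}
Assume that $f$ and $g$ are not both special. There exists $\kappa_1=\kappa_1(f,g)\ge1$ such that each curve $C$ which is neither fibral nor preperiodic under $F$ satisfies
\[
\max\{2,\ \deg C,\ \deg F^m(C)\}\ge d^{\,m/\kappa_1}\qquad\text{for all }m\ge0 .
\]
\end{thm}

The point is that $\kappa_1$ does not depend on $C$. The statement is false for $f=g=z^d$, as the line $Y=2X$ shows.

\subsection{Strategy of the proof}
A polynomial which vanishes to high order on a finite set bounds the gcd relative to that set, at each point where the polynomial is non-zero. This idea is used by Garc\'ia-Fritz--Pasten \cite[Thm.~3.1]{GP}, and Matsuzawa \cite{Mat25} applies it to an iterated preimage of the target. In our case $F^{-k}(\alpha,\beta)$ has $d^{2k}$ points. So a polynomial of degree about $M$ can be made to vanish there to order about $M/d^k$, and evaluating it at $P_n$ only returns the trivial bound $O(d^{n+k})$ for the gcd at time $n+k$.

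We use \emph{one polynomial for many $k$ at once}. Vanishing to order $\tau_kM/d^k$ on $F^{-k}(\alpha,\beta)$ imposes about $\tau_k^2M^2$ conditions, while the gain is linear in $\tau_k$. The gains add up, because the gcds at different times are almost coprime. This bounds the sum of the squares of the normalized gcds. All the estimates are polynomial in $d^k$, and the height of $P_n$ is of order $d^n$. So $k$ may run up to a fixed multiple of $n$, and $O(\log N)$ such ranges cover $[n_0,N]$.

The difficulty is that the polynomial may vanish at $P_n$. Then $P_n$ lies on a curve $C$. This curve changes with $n$, so the Dynamical Mordell--Lang Theorem does not exclude it. We show that the gcd at time $n+k$ is then controlled by the multiplicity of $F^k(C)$ at $(\alpha,\beta)$. The genus formula bounds these multiplicities, but only on ranges of $k$ whose length is the logarithm of the current degree. Theorem~\ref{ThmGrowth} shows that $O(\log n)$ such ranges suffice. This accounts for the second factor $\log N$.

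To prove Theorem~\ref{ThmGrowth}, we write a branch of $C$ at infinity in B\"ottcher coordinates. If the degree grows slowly, the branch is very close to a monomial one, with some coefficient $\xi$. A determinant, combined with a lower bound for heights, forces $\xi$ to be a root of unity. A Galois argument then shows that $C$ is preperiodic. Exact algebraic relations between B\"ottcher coordinates were studied by Becker--Bergweiler \cite{BB} and Nguyen \cite{Nguyen}; here we need approximate relations.

\subsection{Organization of the paper}
In \S\ref{SecPrelim} we fix notation and recall standard height estimates. Theorem~\ref{ThmGrowth} is proved in \S\ref{SecGrowth}, and is used in \S\ref{SecMult} to bound multiplicities along the orbit of a curve. The auxiliary polynomials appear in \S\ref{SecFirst}. Theorems~\ref{ThmSquare} and~\ref{ThmMain} are proved in \S\ref{SecProofs}.

\section{Notation and preliminaries}\label{SecPrelim}

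\subsection{Heights and greatest common divisors}
Sums over $v$ run over the places of a number field containing all the numbers involved. The absolute values are normalized so that the product formula holds and
\[
h(z_1,\ldots,z_r):=\sum\nolimits_v\log\max\{1,|z_1|_v,\ldots,|z_r|_v\}
\]
is the absolute logarithmic height. Put $\ell_v(z):=\max\{0,-\log|z|_v\}$, so that $\sum_v\ell_v(z)=h(z)$ for $z\neq0$. Following \cite{Sil05}, define
\begin{equation}\label{EqG}
\lambda_v(u,w):=\min\{\ell_v(u),\ell_v(w)\},\qquad G(u,w):=\sum\nolimits_v\lambda_v(u,w),
\end{equation}
with $G(0,0)=+\infty$. Then $G(u,w)\le h(u)$ for $u\ne0$. Since $\ell_v(zz')\le\ell_v(z)+\ell_v(z')$, non-zero algebraic numbers satisfy
\begin{equation}\label{EqSubadd}
G\Big(r\prod\nolimits_i u_i,\ r'\prod\nolimits_j w_j\Big)\le h(r)+h(r')+\sum\nolimits_{i,j}G(u_i,w_j).
\end{equation}

\subsection{Sizes of polynomials}
All our polynomials have coefficients in $\Qb$ and at most four variables. The \emph{size} of a polynomial is the maximum of its total degree and of the height of the tuple of its coefficients. For $H\ge2$, the symbol $H^{O(1)}$ denotes a quantity bounded above by a fixed power of $H$.

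\begin{lemma}\label{LemSize}
Let $H\ge2$. The following hold with absolute exponents.
\begin{enumerate}
\item[(i)] Sums and products of at most $H$ polynomials of size $\le H$ have size $H^{O(1)}$. The same is true for determinants of order $\le H$ with such entries, for resultants of two such polynomials, and for the result of substituting such polynomials into one another once.
\item[(ii)] Consider a matrix with at most $H$ rows and columns, whose entries are algebraic numbers of height $\le H$. Its kernel has a basis of vectors of height $H^{O(1)}$. If it is invertible, the entries of its inverse have height $H^{O(1)}$.
\item[(iii)] A factor of a non-zero polynomial of size $\le H$, scaled so that one coefficient is $1$, has size $H^{O(1)}$. In particular, in one variable the roots have height $H^{O(1)}$.
\item[(iv)] The common zeros of two coprime polynomials in $\Qb[X,Y]$ of size $\le H$ have height $H^{O(1)}$.
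\item[(v)] If $R$ has size $\le H$, there are $\omega_v\ge0$ with $\sum_v\omega_v=H^{O(1)}$ such that $\log|R(\mathbf z)|_v\le\omega_v+\max_{\mathbf i}\log|\mathbf z^{\mathbf i}|_v$. Here $\mathbf z^{\mathbf i}$ runs over the monomials occurring in $R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (i) and (v) follow from the triangle inequality, and (ii) from (i) by Cramer's rule. Part (iii) follows from the lemmas of Gauss and Gelfond \cite[\S1.6]{BG}. For (iv), eliminate each variable in turn by a resultant and use (iii).
\end{proof}

\subsection{Polynomial dynamics}
The canonical height $\hat h_f$ of \cite{CS} satisfies $\hat h_f\circ f=d\,\hat h_f$, differs from $h$ by a bounded function, and vanishes exactly at the preperiodic points. So $h(f^n(a))\asymp d^n$ for large $n$ if $a$ is not preperiodic, and the iterated preimages of a given point have bounded height. An induction with the triangle inequality shows that $f^k$ has size $O((k+1)d^k)$.

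Set $\rho:=\sqrt{d(d-1)}<d$.

\begin{lemma}\label{LemRam}
If $\alpha\in\Qb$ is not exceptional for $f$, then each root of $f^m-\alpha$ has multiplicity at most $d\rho^m$. If $f$ is not special, then no $\alpha\in\Qb$ is exceptional.
\end{lemma}
\begin{proof}
The multiplicity of a root $z$ is the product of the local degrees of $f$ at $z,f(z),\ldots,f^{m-1}(z)$. At most one point of $\Qb$ has local degree $d$. If two consecutive factors equal $d$, this point is fixed, so it equals $\alpha$ and $\alpha$ is exceptional. Hence two consecutive factors have product at most $\rho^2$, which gives the bound. If $\alpha$ is exceptional, then $f-\alpha$ is a multiple of $(z-\alpha)^d$, so $f$ is conjugate to $z^d$.
\end{proof}

\subsection{Plane curves}\label{SubsecCurves}
For a curve $C$, write $C_j:=F^j(C)$ and $e_j:=\deg C_j$, and let $\delta_j$ be the degree of the finite map $F^j\colon C\to C_j$. Denote by $x,y$ the coordinate functions on $C$. With $p$ running over the points of the smooth projective model of $C$, we have
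\begin{equation}\label{EqDegMult}
\begin{aligned}
\deg C&=\sum\nolimits_p\max\{0,-\ord_px,-\ord_py\},\\
\mult_{(\alpha,\beta)}C&=\sum\nolimits_p\max\big\{0,\min\{\ord_p(x-\alpha),\ord_p(y-\beta)\}\big\}.
\end{aligned}
\end{equation}
Pulling back the first formula for $C_j$ to $C$, we get
\begin{equation}\label{EqDeg}
\delta_je_j=d^je_0 .
\end{equation}
If $C$ is not fibral, then $x$ and $y$ are non-constant functions of degree at most $e_0$.

\section{Growth of the degrees of curves}\label{SecGrowth}

This section proves Theorem~\ref{ThmGrowth}. By symmetry, we may assume that $f$ is not special. After rescaling the two coordinates, we may assume that $f$ and $g$ are monic, with coefficients in a number field $K$. The exponents $O(1)$ in this section depend only on $f$ and $g$.

\subsection{B\"ottcher coordinates}
The formal series
\[
\phi_f(z):=z\prod_{k\ge0}\left(\frac{f^{k+1}(z)}{f^k(z)^d}\right)^{1/d^{k+1}}\in z+K[[z^{-1}]]
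\]
satisfies $\phi_f\circ f=\phi_f^d$. Its compositional inverse
\[
\psi_f(w)=w+\sum_{i\ge1}b_i(f)\,w^{1-i}
\]
satisfies $f(\psi_f(w))=\psi_f(w^d)$. We use two facts.

First, $h(b_i(f))=O(i)$. Indeed, both series have $v$-integral coefficients at each finite place $v\nmid d$ at which $f$ is integral. At each of the remaining places, the $k$-th fraction in the product tends to $1$ doubly exponentially in $k$, uniformly for $|z|_v$ large. So $\phi_f$ converges near $\infty$, and hence so does $\psi_f$.

Second, by Becker--Bergweiler \cite{BB}, \emph{$\phi_f$ is transcendental over $\Qb(z)$ when $f$ is not special}.

\subsection{Branches at infinity}
Let $C$ be a non-fibral curve, and let $p$ be a pole of $y$, of order $B$. If $x$ also has a pole at $p$, of order $A$, we choose a formal uniformizer $s$ at $p$ such that
\begin{equation}\label{EqBranch}
\phi_f(x)=s^{-A},\qquad \phi_g(y)=\xi s^{-B}\exp(\eta(s)),
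\end{equation}
with $\xi\in\Qb^\times$ and $\eta\in s\Qb[[s]]$.

\begin{lemma}\label{LemBranch}
Let $m\ge0$ and $E\ge\max\{e_0,e_m\}$.
\begin{enumerate}
\item[(i)] If $x$ has no pole at $p$, then $(d/\rho)^m\le dE^2$.
\item[(ii)] If $x$ has a pole at $p$, then $\ord_s\eta\ge d^m/E$, and $e_j\le E^2$ for all $0\le j\le m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $r_j$ be the ramification index of $C\to C_j$ at $p$. The function $g^m(y)$ has a pole of order $Bd^m$ at $p$, and it is the pullback of a function of degree $\le E$ on $C_m$. So $r_m\ge d^m/E$.

In case (i), Lemma~\ref{LemRam} gives $r_m\le\ord_p\big(f^m(x)-f^m(x(p))\big)\le E\cdot d\rho^m$. This proves (i).

In case (ii), we have
\[
\phi_f(f^j(x))=s^{-Ad^j},\qquad\phi_g(g^j(y))=\xi^{d^j}s^{-Bd^j}\exp(d^j\eta(s)).
\]
So the completion of $\Qb(C_j)$ in $\Qb((s))$ is generated over $\Qb((s^{Ad^j}))$ by the second of these two series. By Kummer theory, $r_j$ is the number of roots of unity $\zeta$ such that $s\mapsto\zeta s$ fixes both series. In other words,
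\[
r_j=\gcd(Ad^j,\ Bd^j,\ L),
\]
where $L$ is the gcd of the exponents occurring in $\eta$, and $L=0$ if $\eta=0$. In particular $r_m\mid L$, so $\ord_s\eta\ge r_m\ge d^m/E$.

The integer $q:=Ad^m/r_m$ is the order of a pole of the first coordinate on $C_m$, so $q\le E$. For $j\le m$ we have $d^j\mid qr_m$, and $\gcd(d^j,r_m)$ divides $r_j$. Hence
\[
\delta_j\ge r_j\ge\gcd(d^j,r_m)\ge d^j/E .
\]
Now \eqref{EqDeg} gives $e_j\le E^2$.
\end{proof}

\begin{lemma}\label{LemNoPeriodic}
Each curve which is periodic under the map $(f,z^d)$ is fibral.
\end{lemma}
\begin{proof}
Suppose that $C$ is periodic and non-fibral, and apply Lemma~\ref{LemBranch} with $g=z^d$. The degrees $e_m$ are bounded, so we may fix $E$ and let $m\to\infty$. By (i), $x$ has a pole at $p$. By (ii), $\eta=0$. Since $\phi_g(y)=y$, we get $y^A=\xi^A\phi_f(x)^B$ from \eqref{EqBranch}. But $y$ is algebraic over $\Qb(x)$. This contradicts the transcendence of $\phi_f$.
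\end{proof}

\subsection{Contact with monomial branches}\label{SubsecContact}
Fix integers $E\ge2$ and $1\le A,B\le E$. For $\xi\in\Qb^\times$, consider the formal branch
\[
\Gamma_\xi(t):=\big(\psi_f(t^{-A}),\ \psi_g(\xi t^{-B})\big),\qquad\text{so that}\quad F(\Gamma_\xi(t))=\Gamma_{\xi^d}(t^d).
\]
For $Q\in\Qb[X,Y]$, set $\ord_\xi Q:=\ord_tQ(\Gamma_\xi(t))\in\Z\cup\{+\infty\}$. We have $\ord_\xi Q\ge-E\deg Q$. If $Q\ne0$ involves only one of the variables, then $\ord_\xi Q\le0$.

\begin{lemma}\label{LemBezout}
If $Q,Q'$ are non-zero and coprime, of degrees at most $D,D'\ge1$, then $\min\{\ord_\xi Q,\ord_\xi Q'\}\le3EDD'$.
\end{lemma}
\begin{proof}
We may assume that both polynomials involve $Y$. Their resultant with respect to $Y$ is a non-zero $R\in\Qb[X]$, and $R=UQ+U'Q'$ with $U,U'$ of degree at most $3DD'$. The claim follows, since $\ord_\xi R\le0$.
\end{proof}

The next lemma combines the use of a functional equation, as in the zero estimates of Mahler's method \cite{Nishioka}, with the Galois argument of Ihara, Serre and Tate for torsion points on curves \cite{Lang}. Set $c_3:=3d^{[K:\Q]}$.

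\begin{lemma}\label{LemTorsion}
Let $\xi$ be a root of unity of order prime to $d$. Let $Q$ be irreducible of degree at most $D$, with $\ord_\xi Q>c_3ED^2$. Then the curve $C=\{Q=0\}$ is periodic under $F$.
\end{lemma}
\begin{proof}
Let $l$ be the order of $\xi$. The image of $\Gal(\Qb/K)$ in $(\Z/l\Z)^\times$ has index at most $[K:\Q]$. So there are $1\le r\le[K:\Q]$ and $\sigma\in\Gal(\Qb/K)$ with $\sigma(\xi)=\xi^{d^r}$. The polynomial $Q':=Q^\sigma\circ F^r$ has degree at most $d^rD$. Since $\psi_f$ and $\psi_g$ have coefficients in $K$,
\[
\ord_\xi Q'=d^r\ord_{\sigma(\xi)}Q^\sigma=d^r\ord_\xi Q .
\]
By Lemma~\ref{LemBezout}, $Q$ divides $Q'$. So $F^r(C)=C^\sigma$. As $F$ is defined over $K$, we get $F^{ri}(C)=C^{\sigma^i}$ for all $i\ge1$, and this equals $C$ for some $i$.
\end{proof}

\begin{lemma}\label{LemDet}
Set $D:=E^2$ and $T:=2c_3E^7$. There is a non-zero $\Delta\in K[z]$ of size $E^{O(1)}$ with the following property: if $\ord_\xi Q\ge T$ for some non-zero $Q$ of degree at most $D$, then $\Delta(1/\xi)=0$.
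\end{lemma}
\begin{proof}
Set $X(t):=\psi_f(t^{-A})$ and
\[
Y_z(t):=t^{-B}+\sum_{i\ge1}b_i(g)\,z^it^{(i-1)B},\qquad\text{so that}\quad\psi_g(\xi t^{-B})=\xi\,Y_{1/\xi}(t).
\]
Let $\mathcal M(z)$ be the matrix with columns indexed by the pairs $(i,l)$ of non-negative integers with $i+l\le D$, and rows indexed by the integers $-ED\le\nu<T$, whose entry is the coefficient of $t^\nu$ in $X(t)^iY_z(t)^l$. Only the first $T+ED$ coefficients of $\psi_f$ and $\psi_g$ are involved. So by Lemma~\ref{LemSize}(i), the entries and the minors of $\mathcal M(z)$ are elements of $K[z]$ of size $E^{O(1)}$.

If $Q=\sum q_{il}X^iY^l$ is as in the statement, then $(q_{il}\xi^l)$ is a non-zero vector in the kernel of $\mathcal M(1/\xi)$. It therefore suffices to show that $\mathcal M(0)$ is injective. We can then take for $\Delta$ a minor which involves all the columns and does not vanish at $0$.

Now $(X(t),Y_0(t))$ is the branch $\Gamma_1$ for the pair $(f,z^d)$. If $\mathcal M(0)$ is not injective, some non-zero polynomial of degree $\le D$ has order $\ge T$ along this branch. One of its irreducible factors has order $\ge T/D>c_3ED^2$. Having positive order, this factor involves both variables. By Lemma~\ref{LemTorsion} for the pair $(f,z^d)$, it defines a periodic curve. This contradicts Lemma~\ref{LemNoPeriodic}.
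\end{proof}

\subsection{Proof of Theorem~\ref{ThmGrowth}}
Let $C$ be non-fibral, set $E:=\max\{2,e_0,e_m\}$, and assume that $d^m>E^{\kappa_1}$. We show that $C$ is preperiodic if $\kappa_1$ is large enough in terms of $f$ and $g$.

Let $p$ be a pole of $y$. For large $\kappa_1$, Lemma~\ref{LemBranch}(i) shows that $p$ is also a pole of $x$. Define $A,B,\xi,\eta$ by \eqref{EqBranch}. Then $A,B\le E$, and \S\ref{SubsecContact} applies.

For $0\le j\le m$, let $Q_j$ be an irreducible equation of $C_j$. By Lemma~\ref{LemBranch}(ii), its degree is at most $D=E^2$. With $t=s^{d^j}$, we have
\[
Q_j\Big(\psi_f(t^{-A}),\ \psi_g\big(\xi^{d^j}t^{-B}\exp(d^j\eta(s))\big)\Big)=0 .
\]
Replacing the exponential by $1$ multiplies the second argument by $1+O(s^{\ord_s\eta})$. Each monomial of $Q_j$ contributes a pole of order at most $E^3d^j$ in $s$, and $\ord_s\eta\ge d^m/E$. Hence
\[
\ord_{\xi^{d^j}}Q_j\ge d^{m-j}/E-E^3 .
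\]
For large $\kappa_1$, the right hand side is at least $T$ whenever $j\le m/2$.

Take $j:=\lfloor m/2\rfloor$. By Lemma~\ref{LemDet}, both $\xi^{-1}$ and $\xi^{-d^j}$ are roots of $\Delta$. So
\[
[\Q(\xi):\Q]\le E^{O(1)},\qquad h(\xi)\le d^{-j}E^{O(1)}\le E^{O(1)-\kappa_1/2}.
\]
By Dobrowolski \cite{Dob}, a non-zero algebraic number of degree $\nu$ which is not a root of unity has height at least $c\nu^{-2}$, with $c>0$ absolute. So for large $\kappa_1$, the number $\xi$ is a root of unity. Its order is at most $2[\Q(\xi):\Q]^2\le E^{O(1)}$, and this is at most $2^j$ for large $\kappa_1$. Hence the order of $\xi^{d^j}$ is prime to $d$. Since $T>c_3ED^2$, Lemma~\ref{LemTorsion} shows that $C_j$ is periodic. So $C$ is preperiodic. \qed

\section{Multiplicities along the orbit of a curve}\label{SecMult}

In this section, $\alpha$ and $\beta$ are admissible for $f$ and $g$ respectively. Then $f^k-\alpha$ and $g^k-\beta$ have simple roots. So the set
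\[
Z_k:=F^{-k}(\alpha,\beta)
\]
is a grid of $d^k\times d^k$ points. These sets are pairwise disjoint, because $\alpha$ is not periodic. For a curve $C$, define
\[
\theta_k(C):=\frac{\mult_{(\alpha,\beta)}C_k}{\deg C_k}.
\]
Notice that $\theta_k(C_j)=\theta_{j+k}(C)$.

\subsection{Short ranges}

\begin{lemma}\label{LemGenus}
For each curve $C$ of degree $e$, we have
\begin{equation}\label{EqTheta}
\theta_k(C)=\frac1{d^ke}\sum_{z\in Z_k}\mult_zC,
\end{equation}
and $\sum_{0\le k\le\log_de}\theta_k(C)^2\le5$.
\end{lemma}
\begin{proof}
At each point of $Z_k$, the polynomials $f^k(X)-\alpha$ and $g^k(Y)-\beta$ generate the maximal ideal. So pulling back the second formula of \eqref{EqDegMult} from $C_k$ to $C$ gives $\delta_k\mult_{(\alpha,\beta)}C_k=\sum_{z\in Z_k}\mult_zC$. Together with \eqref{EqDeg}, this is \eqref{EqTheta}.

Write $\mu_z:=\mult_zC$ and $s_k:=\sum_{z\in Z_k}\mu_z(\mu_z-1)$. We have $\mu_z\le1+\sqrt{\mu_z(\mu_z-1)}$. So the Cauchy--Schwarz inequality gives
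\[
\theta_k(C)\le\frac{d^{2k}+d^k\sqrt{s_k}}{d^ke}=\frac{d^k}{e}+\frac{\sqrt{s_k}}{e}.
\]
The $Z_k$ are disjoint and $C$ is irreducible, so $\sum_ks_k\le(e-1)(e-2)$ by the genus formula. Also $\sum_{d^k\le e}d^{2k}\le\frac43e^2$. The sum in the lemma is thus at most $2\cdot\frac43+2\le5$.
\end{proof}

\subsection{Long ranges}

\begin{prop}\label{PropCurve}
Assume that $f$ and $g$ are not both special. There is $c_4=c_4(f,g)$ such that each curve $C$ which is neither fibral nor preperiodic satisfies
\[
\sum_{k=0}^W\theta_k(C)^2\le c_4\log(W+2)\qquad\text{for all integers }W\ge0 .
\]
\end{prop}
\begin{proof}
For $0\le j\le W$, let $I_j$ be the set of integers in $[j,\,j+\log_de_j]$. Lemma~\ref{LemGenus}, applied to $C_j$, gives $\sum_{k\in I_j}\theta_k(C)^2\le5$. So it suffices to cover $\{0,\ldots,W\}$ by $O(\log(W+2))$ of the sets $I_j$.

Choose $j_0\in\{0,\ldots,W\}$ with $e_{j_0}$ minimal. For $0\le j\le W$, apply Theorem~\ref{ThmGrowth} to the curve $C_{\min\{j,j_0\}}$ with $m=|j-j_0|$. We get $de_j\ge\max\{2,e_j\}\ge d^{|j-j_0|/\kappa_1}$. Hence
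\[
\#I_j\ge\frac{1+\log_de_j}{2}\ge\frac{|j-j_0|}{2\kappa_1}.
\]
Apart from $j_0$, the set $\{0,\ldots,W\}$ splits into $O(\log(W+2))$ intervals, each defined by the sign of $j-j_0$ and a condition $2^i\le|j-j_0|<2^{i+1}$. Such an interval has at most $2^i$ elements, and each $I_j$ starting in it has at least $2^i/(2\kappa_1)$ elements. Going from left to right, we cover it by at most $2\kappa_1+1$ sets $I_j$.
\end{proof}

\section{A first bound on the greatest common divisors}\label{SecFirst}

Let $a,b,H_0,\alpha,\beta$ be as in Theorem~\ref{ThmSquare}; the hypotheses of its parts (i) and (ii) are not needed yet. In this section, all implied constants depend only on $f,g,a,b,H_0$. For large $n$, the heights of $x_n$, $y_n$, $x_n-\alpha$ and $y_n-\beta$ are all $\asymp d^n$. In particular,
\begin{equation}\label{EqTrivial}
\gamma_n:=\frac{G(x_n-\alpha,\,y_n-\beta)}{d^n}\ll1 .
\end{equation}

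\begin{prop}\label{PropFirst}
There are $c_0>0$ and $n_0\ge2$, depending only on $f,g,a,b,H_0$, such that for all $n\ge n_0$ and $W:=\lfloor c_0n\rfloor$, one of the following holds.
\begin{enumerate}
\item[(a)] We have $\sum_{k=0}^W\gamma_{n+k}^2\ll1$.
\item[(b)] The point $P_n$ lies on a non-fibral curve $C$, defined over $\Q(x_n,y_n)$, such that
\[
\gamma_{n+k}\ll\theta_k(C)+d^{-n/2}\qquad\text{for all }0\le k\le W .
\]
\end{enumerate}
\end{prop}

\subsection{Points on a curve}
The following lemma is a weak, one-sided form of the theorem of Skolem and Abouzaid \cite{Abouzaid}, which Bartolom\'e \cite{Bartolome} extended to singular points. We include a short proof of this form.

\begin{lemma}\label{LemSkolem}
There is an absolute constant $\kappa_2$ with the following property. Let $H\ge2$, and let $Q\in\Qb[X,Y]$ be irreducible, of size $\le H$, of degree $e$, and of multiplicity $\mu\ge0$ at the origin. If $Q(u,w)=0$ and $h(u,w)>H^{\kappa_2}$, then
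\[
G(u,w)\le\frac{4\mu}{e}\,h(u,w)+H^{\kappa_2}.
\]
\end{lemma}
\begin{proof}
If $e=\mu=1$, this follows from $G(u,w)\le h(u,w)$. In the other cases we construct an integer $t\ge1$ and polynomials $R\neq0$ and $U$, of size $H^{O(1)}$, such that
\begin{equation}\label{EqSkolem}
\deg R<e,\qquad\frac{\deg R}{t}\le\frac{4\mu}{e},\qquad R-UQ\in(X,Y)^t .
\end{equation}
If $\mu=0$, take $t=1$, $U=1$ and $R=Q(0,0)$. If $\mu\ge1$ and $e\ge2$, take $t:=\lfloor e^2/(2\mu)\rfloor$. Since $\mu\le e$, we have $t\ge1$ and hence $t\ge e^2/(4\mu)$. The ideal $(Q)+(X,Y)^t$ has codimension at most $\mu t\le e^2/2$ in $\Qb[X,Y]$, whereas the polynomials of degree $<e$ form a space of dimension $e(e+1)/2$. So there is a pair $(R,U)$ satisfying \eqref{EqSkolem} with $R\ne0$ and $\deg U<t$. The last condition in \eqref{EqSkolem} is linear in $(R,U)$. By Lemma~\ref{LemSize}(ii), the solutions have a basis of height $H^{O(1)}$, and some member of this basis has $R\ne0$.

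As $\deg R<e$, the polynomials $R$ and $Q$ are coprime. So $R(u,w)\ne0$ by Lemma~\ref{LemSize}(iv), if $\kappa_2$ is large. Apply Lemma~\ref{LemSize}(v) to $R$ at the places with $\lambda_v(u,w)=0$, and to $R-UQ$ at the other places. We get, for all $v$,
\[
\log|R(u,w)|_v\le\omega_v+\deg R\cdot\log\max\{1,|u|_v,|w|_v\}-t\lambda_v(u,w),
\]
with $\sum_v\omega_v=H^{O(1)}$. The product formula now gives $tG(u,w)\le\deg R\cdot h(u,w)+H^{O(1)}$. Divide by $t$ and use \eqref{EqSkolem}.
\end{proof}

\subsection{Construction of the auxiliary polynomial}
We start the proof of Proposition~\ref{PropFirst}. Set $M:=d^W$. Finitely many bounds of the form $M^{O(1)}$ occur below, and their exponents do not depend on $c_0$ or $n$. \emph{We choose $c_0$ so small that each of them is at most $d^{n/2}$, and then choose $n_0$ large.} In particular $W\ge1$, and each of these bounds is smaller than the heights of $x_{n+k}$, $y_{n+k}$ and $x_{n+k}-\alpha$ for all $k\ge0$.

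Set $S:=\big(\sum_{k=0}^W\gamma_{n+k}^2\big)^{1/2}$. We may assume $S>0$. For $0\le k\le W$, define
\[
t_k:=\left\lfloor\frac{\gamma_{n+k}}{S}\cdot\frac{M}{d^k}\right\rfloor\le M,\qquad u_k:=f^k(X)-\alpha,\qquad w_k:=g^k(Y)-\beta .
\]
The polynomials $u_k$ and $w_k$ have size $M^{O(1)}$.

Let $V$ be the space of polynomials in $\Qb[X,Y]$ of degree $<2M$ in each variable. For each $k$, an element $R\in V$ has a unique expansion
\begin{equation}\label{EqExpansion}
R=\sum\nolimits_{i,j}R^{(k)}_{ij}\,u_k^iw_k^j,
\end{equation}
with $R^{(k)}_{ij}$ of degree $<d^k$ in each variable. By Lemma~\ref{LemSize}(i) and (ii), the coefficients of the $R^{(k)}_{ij}$ are linear forms of height $M^{O(1)}$ in the coefficients of $R$. We impose
\begin{equation}\label{EqConditions}
R^{(k)}_{ij}=0\qquad\text{whenever }0\le k\le W\text{ and }i+j<t_k .
\end{equation}
The number of these linear conditions is at most
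\[
\sum_{k=0}^Wd^{2k}\,\frac{t_k(t_k+1)}2\le\sum_{k=0}^Wd^{2k}t_k^2\le M^2<\dim V .
\]
So Lemma~\ref{LemSize}(ii) gives a non-zero $R\in V$ satisfying \eqref{EqConditions}, such that $R$ and all the $R^{(k)}_{ij}$ have size $M^{O(1)}$.

\subsection{End of the proof of Proposition~\ref{PropFirst}}
There are two cases.

\vskip 0.4em
\noindent\boxed{\text{Case $R(P_n)\ne0$}} We prove (a). Write $\lambda_{k,v}:=\lambda_v(x_{n+k}-\alpha,\,y_{n+k}-\beta)$. If $\lambda_{k,v}>0$, then $|u_k(P_n)|_v$ and $|w_k(P_n)|_v$ are at most $\exp(-\lambda_{k,v})$. Estimate $R(P_n)$ by \eqref{EqExpansion} and \eqref{EqConditions} for such $k$, and directly if there is no such $k$. By Lemma~\ref{LemSize}(v), we get
\[
\log|R(P_n)|_v\le\omega_v+4M\log\max\{1,|x_n|_v,|y_n|_v\}-\max_kt_k\lambda_{k,v},
\]
with $\sum_v\omega_v=M^{O(1)}$. So the product formula gives
\begin{equation}\label{EqMax}
\sum\nolimits_v\max_kt_k\lambda_{k,v}\le4M\,h(P_n)+M^{O(1)}\ll Md^n .
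\end{equation}

Next we replace the maximum by a sum. Let $0\le k<l\le W$ and $u:=x_{n+k}-\alpha$. Then
\[
f^{l-k}(\alpha)-\alpha=(x_{n+l}-\alpha)-\big(f^{l-k}(\alpha+u)-f^{l-k}(\alpha)\big).
\]
The last bracket is a polynomial in $u$ of size $M^{O(1)}$ without constant term. Hence
\[
\min\{\lambda_{k,v},\lambda_{l,v}\}\le\ell_v\big(f^{l-k}(\alpha)-\alpha\big)+\omega'_v,
\]
with $\omega'_v\ge0$ and $\sum_v\omega'_v=M^{O(1)}$. The number $f^{l-k}(\alpha)-\alpha$ has height $M^{O(1)}$, and it is non-zero because $\alpha$ is not periodic. So $\sum_v\min\{\lambda_{k,v},\lambda_{l,v}\}\le M^{O(1)}$. Singling out an index for which $\lambda_{k,v}$ is largest, we see that
\[
\sum_kt_k\lambda_{k,v}\le\max_kt_k\lambda_{k,v}+M\sum_{k<l}\min\{\lambda_{k,v},\lambda_{l,v}\}.
\]
Sum over $v$ and use \eqref{EqMax}. This yields $\sum_kt_k\gamma_{n+k}d^{n+k}\ll Md^n$. On the other hand, the choice of $t_k$ and \eqref{EqTrivial} give
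\[
\sum_{k=0}^Wt_k\gamma_{n+k}d^{n+k}\ge Md^nS-\sum_{k=0}^W\gamma_{n+k}d^{n+k}\ge Md^n\big(S-O(1)\big).
\]
So $S\ll1$, which is (a).

\vskip 0.4em
\noindent\boxed{\text{Case $R(P_n)=0$}} We prove (b). Let $Q$ be an irreducible factor of $R$ which vanishes at $P_n$, and let $C:=\{Q=0\}$. By Lemma~\ref{LemSize}(iii) we can take $Q$ of size $M^{O(1)}$. The curve $C$ is not fibral, since otherwise $x_n$ or $y_n$ would have height $M^{O(1)}$. Each conjugate of $Q$ over $\Q(x_n,y_n)$ has the same size and vanishes at $P_n$, so it is proportional to $Q$ by Lemma~\ref{LemSize}(iv). Hence $C$ is defined over $\Q(x_n,y_n)$.

Let $0\le k\le W$. In new variables $X',Y'$, consider the polynomial
\[
\Res_X\Big(u_k(X)-X',\ \Res_Y\big(w_k(Y)-Y',\ Q(X,Y)\big)\Big).
\]
It has size $M^{O(1)}$. Up to a non-zero constant, it is the product of the values of $Q$ on the fiber $F^{-k}(X'+\alpha,Y'+\beta)$. So its zero set is the translate $C_k-(\alpha,\beta)$. By Lemma~\ref{LemSize}(iii), this translate has an irreducible equation of size $M^{O(1)}$. It contains the point $(x_{n+k}-\alpha,\,y_{n+k}-\beta)$, whose height is $\asymp d^{n+k}$. So Lemma~\ref{LemSkolem} applies, and gives
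\[
\gamma_{n+k}d^{n+k}\ll\theta_k(C)\,d^{n+k}+M^{O(1)}.
\]
This proves (b). \qed

\section{Proofs of the main results}\label{SecProofs}

\subsection{Proof of Theorem~\ref{ThmSquare}}
Take $c_0$ and $n_0$ from Proposition~\ref{PropFirst}. The integers in $[n_0,N]$ are covered by $O(\log N)$ intervals $[n,\,n+\lfloor c_0n\rfloor]$ with $n_0\le n\le N$. So, with $W=\lfloor c_0n\rfloor$, it suffices to show that $\sum_{k=0}^W\gamma_{n+k}^2$ is $O(\log n)$ in part (i) and $O(1)$ in part (ii). This is clear if Proposition~\ref{PropFirst}(a) holds. Otherwise, let $C$ be the curve from Proposition~\ref{PropFirst}(b). Then
\[
\sum_{k=0}^W\gamma_{n+k}^2\ll1+\sum_{k=0}^W\theta_k(C)^2 .
\]

In part (i), the curve $C$ is not preperiodic, since it contains $P_n$ and the orbit of $P_n$ is Zariski dense. So the right hand side is $O(\log n)$ by Proposition~\ref{PropCurve}.

In part (ii), the curve $C$ is defined over $K$. If it meets $Z_k$, then it contains $Z_k$, and so it has $d^k$ points on a vertical line. As $C$ is not fibral, this forces $d^k\le\deg C$. By \eqref{EqTheta}, we thus have $\theta_k(C)=0$ for $k>\log_d\deg C$. So the right hand side is at most $6$ by Lemma~\ref{LemGenus}. \qed

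\subsection{Proof of Theorem~\ref{ThmMain}}

\subsubsection{Case: $f$ and $g$ are not both special}
We replace $\alpha$ and $\beta$ by their iterated preimages, most of which are admissible.

Let $\Omega$ be the set of points of $\bigcup_{k\ge0}f^{-k}(\alpha)$ which are not admissible for $f$. This set is finite. Indeed, its periodic points lie in the cycle of $\alpha$. Each of its other points lies in the forward orbit of one of the finitely many critical points. Such an orbit is either finite or passes through $\alpha$ at most once, so it contains only finitely many iterated preimages of $\alpha$.

Let $J\ge1$. By Lemma~\ref{LemRam} we can write
\[
f^J(z)-\alpha=r_J(z)\prod\nolimits_i(z-\alpha_i),
\]
where the $\alpha_i$ are admissible and at most $d^J$ in number, counted with multiplicity, while $r_J$ has its roots in $\Omega$ and has degree $O(\rho^J)$. The leading coefficient of $r_J$ has height $O(d^J)$. Write in the same way $g^J(z)-\beta=r'_J(z)\prod_j(z-\beta_j)$.

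All the $\alpha_i$ and $\beta_j$ have height at most some $H_0$ which is independent of $J$. Take $n_0$ and $c_2$ from Theorem~\ref{ThmSquare} for this $H_0$. Enlarge $n_0$, independently of $J$, so that for $n\ge n_0$ the numbers $x_n$ and $y_n$ are not iterated preimages of $\alpha$ and $\beta$ respectively. Then $r_J(x_n)$ and $r'_J(y_n)$ are non-zero, of height $O(\rho^Jd^n+d^J)$. So \eqref{EqSubadd} gives, for $n\ge n_0$,
\begin{equation}\label{EqReduction}
\frac{G(x_{n+J}-\alpha,\,y_{n+J}-\beta)}{d^{n+J}}\le\Theta_n+c_5\big((\rho/d)^J+d^{-n}\big),
\end{equation}
where $c_5$ is independent of $n$ and $J$, and
\[
\Theta_n:=\frac1{d^J}\sum_{i,j}\frac{G(x_n-\alpha_i,\,y_n-\beta_j)}{d^n}.
\]
There are at most $d^{2J}$ pairs $(i,j)$. So Theorem~\ref{ThmSquare}(i) and the triangle inequality in $\ell^2$ give
\begin{equation}\label{EqThetaSum}
\sum_{n_0\le n\le N}\Theta_n^2\le c_2\,d^{2J}(\log N)^2 .
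\end{equation}

Let $0<\varepsilon\le1$. Choose $J$ and $n_1\ge n_0$, both $O(1+\log(1/\varepsilon))$, such that the last term of \eqref{EqReduction} is at most $\varepsilon/2$ for $n\ge n_1$. If $n\ge n_1$ and the index $n+J$ is counted in \eqref{EqMain}, then $\Theta_n>\varepsilon/2$. By \eqref{EqThetaSum}, the left hand side of \eqref{EqMain} is therefore at most
\[
n_1+J+4c_2\,\varepsilon^{-2}d^{2J}(\log N)^2\le c_1\varepsilon^{-\kappa}(\log N)^2,
\]
for suitable $c_1$ and $\kappa$.

\subsubsection{Case: $f$ and $g$ are both special}
This case is known, with finitely many exceptions; we recall the deduction. Corvaja--Zannier \cite{CZ} (see also \cite[Thm.~1.1]{Levin}) proved the following. For a finitely generated subgroup of $(\Qb^\times)^2$ and $\varepsilon'>0$, the inequality
\[
G(u-1,w-1)\le\varepsilon'\max\{h(u),h(w)\}
\]
holds for all its elements $(u,w)$ outside a finite union of translates of proper algebraic subgroups.

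We can write $x_n=\pi(u_n)$ with $u_n=\pm u^{d^n}$ and $u\in\Qb^\times$, where $\pi(z)$ is an affine function of $z$ or of $z+z^{-1}$. Similarly $y_n=\pi'(w_n)$ with $w_n=\pm w^{d^n}$. The numbers $u$ and $w$ are multiplicatively independent, because the orbit is Zariski dense. So each translate of a proper algebraic subgroup contains $(u_n,w_n)$ for only finitely many $n$.

As $\alpha$ is not exceptional, the zeros $\zeta$ of $\pi-\alpha$ lie in $\Qb^\times$. Hence $\ell_v(x_n-\alpha)\le\sum_\zeta\ell_v(u_n/\zeta-1)+\omega_v$, where the zeros are counted with multiplicity, and the $\omega_v\ge0$ are independent of $n$ and almost all zero. The same holds for $y_n-\beta$ and the zeros $\zeta'$ of $\pi'-\beta$. So
\[
G(x_n-\alpha,\,y_n-\beta)\le\sum_{\zeta,\zeta'}G(u_n/\zeta-1,\ w_n/\zeta'-1)+O(1)=o(d^n).
\]
This completes the proof of Theorem~\ref{ThmMain}. \qed

\end{document}
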